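\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Mergelyan's theorem for $\CC$-convex sets]{Mergelyan's theorem for arbitrary $\CC$-convex compact sets in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset\CC^d$ be a compact set whose sections by complex lines are connected and have connected complement. We prove that every continuous function on $K$ which is holomorphic along the analytic discs in $K$ is a uniform limit of polynomials. No regularity is assumed, and the interior of $K$ may be empty or disconnected.
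\end{abstract}

\maketitle

\section{Introduction}

The hypothesis of Mergelyan's Theorem is purely topological. If a planar compact set $K$ has connected complement, then the closure $P(K)$ of the polynomials is the whole algebra $A(K)$ of continuous functions holomorphic on the interior $K^\circ$. The classical results in several variables are of another kind. They use a dilation, as for convex bodies, or a product structure, or differentiability. Examples of the last kind are the theorems of Henkin, Kerzman and Lieb on strictly pseudoconvex domains, of Forn\ae ss and Nagel \cite{FN} on certain weakly pseudoconvex domains, and of H\"ormander and Wermer \cite{HW} on totally real manifolds. See the surveys \cite{FFW,Lev}.

Falc\'o, Gauthier, Manolaki and Nestoridis \cite{FGMN} observed that $A(K)$ is too large when $K\subset \CC^d$ contains analytic discs outside its interior. They replaced it by the algebra $A_D(K)$ of continuous functions that are holomorphic on all such discs, and proved approximation theorems for products of planar sets and for graphs. They also proposed $A_D(\widehat K)$, where $\widehat K$ is the polynomial hull, as the natural class of candidates for polynomial approximation on $K$.

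In this paper we prove a Mergelyan theorem in $\CC^d$ whose hypothesis concerns only the topology of the sections of $K$. \emph{If $K\cap L$ and $L\setminus K$ are connected for every complex line $L$, then}
\[
P(K)=A_D(K).
\]
Such sets are called $\CC$-convex \cite{APS}. They can have cusps, infinitely many interior components, and parts without interior. Znamenskii \cite{Zn} has constructed a $\CC$-convex domain with nonrectifiable boundary. Our main result, Theorem \ref{main}, also allows a second, arbitrary factor. Consequently the planar factor in the product theorem \cite[Theorem 4.6]{FGMN} may be replaced by a $\CC$-convex set of any dimension. We do not address the question, discussed in \cite{Lev}, of which smooth pseudoconvex domains have the Mergelyan property.

In Section \ref{planar} we show that the second dimension forces some regularity on the sections of $K$. The underlying phenomenon is due to Znamenskii and Znamenskaya \cite{ZZ}, who proved that sections and projections of $\CC$-convex sets are ``spirally connected''. We prove the version that we need from the beginning. We then deduce a uniform chord-arc estimate for hyperbolic geodesics in the sections. Its last step is the mean width argument of Manselli and Pucci \cite{MP}; see also \cite{DDD}.

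In Section \ref{solid} we prove a dichotomy. Either a complex hyperplane disconnects $K$, or $K$ is the closure of a domain in its affine span and the sections through interior points are closed Jordan domains.

Section \ref{mergelyan} contains the approximation theorems. In the second case of the dichotomy we replace dilations by integrals along geodesics, with the kernel of Mittag-Leffler's summation method. Integration along curves in the sections was used earlier for Kergin interpolation \cite{AP} and for Gleason's problem \cite{LW}. The smoothed function is approximated by the $\bar\partial$ method of \cite{HW}, with a weight built from the dual complement of $K$, and a second smoothing removes the error near the boundary. The first case is eliminated by de Branges' extreme point argument \cite{dB}.

Section \ref{applications} gives some consequences, and Section \ref{appendix} gives examples.

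\section{Sections and projections of $\CC$-convex sets}\label{planar}

Lines, hyperplanes and affine maps are complex. We write $\Delta(p,t)$ for an open disc and $\widehat\CC$ for the Riemann sphere. A planar continuum is \emph{full} if its complement is connected. This is equivalent to the vanishing of its first \v Cech cohomology group.

\begin{defn}
Let $K\subset\CC^d$ be compact. A function $f\in C(K)$ belongs to $A_D(K)$ if $f\circ\phi$ is holomorphic for every injective holomorphic map $\phi$ from a disc into $K$. The set $K$ is \emph{$\CC$-convex} if each nonempty section of $K$ by a line is a full continuum.
\end{defn}

We use the following properties of a $\CC$-convex compact set $K$; see \cite[Theorems 2.3.6 and 2.3.9, Proposition 2.1.9]{APS}.
\begin{itemize}
\item[(F1)] Affine images of $K$ are $\CC$-convex.
\item[(F2)] Every point outside $K$ lies on a hyperplane missing $K$. The projective hyperplanes missing $K$ form an open subset of the dual projective space, and its sections by projective lines are connected.
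\item[(F3)] $K$ is polynomially convex.
\end{itemize}

\begin{lem}\label{basic}
Let $K$ be a $\CC$-convex compact set.
\begin{itemize}
\item[(a)] Every zero-free continuous function on $K$ has a continuous logarithm.
\item[(b)] If $\pi$ is an affine function and $S\subset\pi(K)$ is connected, then $K\cap\pi^{-1}(S)$ is connected.
\end{itemize}
\end{lem}

\begin{proof}
(a) Fix the value of the logarithm at a point $a\in K$. This determines a logarithm on each section through $a$. The logarithm on one section extends continuously to a neighbourhood of that section in $K$. All nearby sections lie in this neighbourhood, and there the two definitions agree. Since the set of lines through $a$ is compact, continuity follows.

(b) The map $\pi|_K$ is closed, and its fibres are connected, because any two points of a fibre lie in a section contained in that fibre.
\end{proof}

Let $E$ be a full continuum and $U=\widehat\CC\setminus E$. For $a,b\in E$ and $q,q'\in U$ put
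\[
[a,b;q,q']=\log\frac{(b-q)(a-q')}{(a-q)(b-q')},
\]
with the continuous branch that vanishes when $a=b$ or $q=q'$. This is the increment of $\log\frac{u-q}{u-q'}$ on $E$ from $a$ to $b$. It is also the increment of $\log\frac{b-u}{a-u}$ along any path in $U$ from $q'$ to $q$. It is M\"obius invariant.

\begin{defn}
A full continuum is \emph{spiral} if $[a,b;q,q']$ never takes a value $iy$ with $y$ real and $|y|\ge2\pi$.
\end{defn}

\begin{prop}\label{spiral}
Let $K$ be a $\CC$-convex compact set not contained in a line. Then its nonempty sections by lines and its images under affine functions are spiral.
\end{prop}

\begin{proof}
By (F1) and (F2) it suffices to exclude the following situation: $\ell$ and $\ell'$ are affine functions without zeros on $K$, and the increment of $\log(\ell/\ell')$ between two points $a,b\in K$ is $2i\theta$ with $\theta\ge\pi$.

Sending $\{\ell'=0\}$ to infinity, we may assume that $z=\ell/\ell'$ is affine. We normalize so that $\log z(a)=-i\theta$ and $\log z(b)=i\theta$. If $\sin\theta=0$, then $z$ is constant on the connected section through $a$ and $b$, and so is $\log z$, which is absurd. Thus $\theta>\pi$ and $\sin\theta\ne0$. Put $\varphi=\im\log z$, $A=z-e^{-i\theta}$ and $B=z-e^{i\theta}$. Then
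\[
|A|^2-|B|^2=4|z|\sin\theta\sin\varphi .
\]
Choose $\varphi_0\in\{0,\pi\}$ so that $|A|>|B|$ when $\varphi$ is slightly less than $\varphi_0$. We have $\varphi(a)<\varphi_0<\varphi(b)$, and $|A|=|B|>0$ on the compact set $\Sigma=\{\varphi=\varphi_0\}\subset K$.

Let $w$ be an affine function which vanishes at $a$ and $b$ but not at some $c\in K$. The section through $c$ and $a$, or the one through $c$ and $b$, meets $\Sigma$. Hence $m=\max_\Sigma|w/A|$ is positive. Let it be attained at $p$. On the line through $a$ and $p$ we have $|w|=m|A|$. The section by this line contains a point $q$ with $\varphi(q)$ slightly less than $\varphi_0$, and so $|w(q)|>m|B(q)|$. Therefore $|w|>m|B|$ on the line through $q$ and $b$, except at $b$. The section by this last line meets $\Sigma$, contradicting the definition of $m$.
\end{proof}

In the next two lemmas $E$ is a spiral continuum, and $X$ is either $E$ or $\widehat\CC\setminus E$.

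\begin{lem}\label{monotone}
Let $a,b\in X\cap\CC$ be distinct and let $v(u)=|u-a|/|u-b|$. There is a set $F\subset X$ such that $F\cap\{s\le v\le s'\}$ is nonempty and connected whenever $0\le s\le s'\le\infty$.
\end{lem}

\begin{proof}
After a M\"obius transformation, $a=0$, $b=\infty$ and $v(u)=|u|$. On $Y=\widehat\CC\setminus X$ there is a continuous argument, and its values at two points of equal modulus differ by less than $2\pi$. Let $I_s$ be the convex hull of its values on $Y\cap\{|u|=s\}$, and put
\[
F=\widehat\CC\setminus\{se^{i\theta}:0<s<\infty,\ \theta\in I_s\}.
\]
If $Y$ is open, then $I_s$ is open of length at most $2\pi$, and $F$ is compact. If $Y$ is compact, then $I_s$ is compact of length less than $2\pi$, and $F$ is open. So $v:F\to[0,\infty]$ is a closed or open surjection with connected fibres, and the lemma follows.
\end{proof}

The next lemma says that a narrow neck and a narrow slit cannot occur at the same place.

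\begin{lem}\label{neck}
Suppose that $X$ is locally connected, $p\in\CC$ and $t\ge100\eta>0$. Suppose also that two points $a,b\in (X\cap\CC)\setminus\Delta(p,t)$ lie in different components of $X_2=X\setminus\overline\Delta(p,\eta)$. Then $X\cap\overline\Delta(p,\eta)$ lies in one component of $X_1=X\cap\Delta(p,t)$.
\end{lem}

\begin{proof}
Let $x\in X\cap\overline\Delta(p,\eta)$. Apply Lemma \ref{monotone} to the pair $x,a$, and put $s=10\eta/|a-p|$. Then $\{v\le s\}\subset\Delta(p,t)$, and $v<s$ on $\overline\Delta(p,\eta)$. Hence the component of $x$ in $X_1$ meets the component of $a$ in $X_2$. The same holds for $b$.

Suppose that $y\in X\cap\overline\Delta(p,\eta)$ lies in another component of $X_1$. Let $\chi_1$ and $\chi_2$ be the characteristic functions of the component of $x$ in $X_1$ and of the component of $a$ in $X_2$. Since $\check H^1(X,\mathbb Z)=0$, the Mayer--Vietoris sequence gives locally constant functions $h_j$ on $X_j$ with $\chi_1\chi_2=h_1+h_2$ on $X_1\cap X_2$. By the first paragraph,
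\[
\chi_1(x')\chi_2(a')=h_1(x')+h_2(a'),\qquad x'\in\{x,y\},\quad a'\in\{a,b\}.
\]
The alternating sum of these four equations is $1=0$.
\end{proof}

We recall some facts about a simply connected domain $G\subsetneq\CC$. Put $\delta(x)=\dist(x,\partial G)$. Geodesics are hyperbolic, and the constants below are absolute.
\begin{itemize}
\item[(G1)] Through each point $x$ of a geodesic $\gamma$ there is a crosscut $\sigma_x$ of diameter at most $C\delta(x)$ which separates the two parts of $\gamma\setminus\{x\}$. This follows from \cite[Corollary 4.18]{Pom}, applied on each side of $\gamma$. Crosscuts include their endpoints.
\item[(G2)] The length and the diameter of a geodesic arc are at most $C$ times those of any curve in $G$ with the same endpoints. This is the Gehring--Hayman theorem \cite[Theorem 4.20]{Pom}.
\item[(G3)] If $s\le\delta(x)/2$, the part of a geodesic in $\Delta(x,s)$ has length at most $Cs$. This follows from Koebe's theorem.
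\item[(G4)] Suppose that a crosscut is closed up to a Jordan curve by an arc outside $G$, possibly reduced to a point. Then the two parts into which it divides $G$ lie on different sides of this curve.
\end{itemize}
By a M\"obius transformation, (G1) and (G4) also apply to the complement in $\widehat\CC$ of a nondegenerate full continuum $E$. In (G1) we then take $x$ close to $E$ and let $C$ depend on $E$.

\begin{lem}\label{jordan}
Let $E$ be a spiral continuum which is neither a point nor a closed Jordan domain. Then there is a Jordan curve in $\widehat\CC$ which meets $E$ in a single point $p$ and separates two points of $E$. In particular $E\setminus\{p\}$ is disconnected.
\end{lem}

\begin{proof}
Let $\phi$ map the unit disc conformally onto $U=\widehat\CC\setminus E$. We claim that $\phi$ extends continuously to the closed disc. Otherwise there are $w_j,w_j'$ tending to one boundary point $w$ with $|\phi(w_j)-\phi(w_j')|\ge5t>0$. By Wolff's lemma \cite[Proposition 2.2]{Pom} there are circular crosscuts $C_k$ centred at $w$, with radii tending to zero, such that $\phi(C_k)$ converges to a point $q$.

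On the geodesic from $\phi(w_j)$ to $\phi(w_j')$ choose a point $p_j$ at distance at least $t$ from both endpoints and from $q$. Then $\phi^{-1}(p_j)\to w$, and we may assume $p_j\to p\in E$. By (G1) and Lemma \ref{neck}, all but finitely many $p_j$ lie in one component of $U\cap\Delta(p,t/2)$. This component must meet $\phi(C_k)$ for all large $k$. That is impossible, since $|p-q|\ge t$, and the claim follows.

As $E$ is not a closed Jordan domain, $\phi$ takes the same value at two boundary points. The image of the chord joining them is a Jordan curve. Both of its sides meet $E$, by (G4) and because $\phi$ is not constant on any boundary arc.
\end{proof}

\begin{prop}\label{chordarc}
Let $G$ be a Jordan domain with spiral closure, and let $\Delta(0,r)\subset G\subset\Delta(0,2)$. If $\gamma$ is a geodesic arc ending at $0$, then every subarc $\gamma[x,y]$ has length at most $C|x-y|$, where $C$ depends only on $r$.
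\end{prop}

\begin{proof}
Order $\gamma$ towards $0$. Fix $\delta_0>0$ so that $\sigma_x$ misses $\Delta(0,r/2)$ whenever $\delta(x)\le\delta_0$. Write $\hat u=1/u$. This map is bi-Lipschitz on $\overline G\setminus\Delta(0,r/2)$. For $a\in\gamma$ with $\delta(a)\le\delta_0$, put $v_a(u)=|\hat u-\hat a|$. This is a constant multiple of the function in Lemma \ref{monotone} for the pair $a,0$. Let $F_a\subset\overline G$ be the set given by that lemma. Note that $|u-a|\le4v_a(u)$ on $\overline G$.

We first show that
\begin{equation}\label{turning}
\diam\gamma[a,y]\le C|a-y|\qquad(a<y).
\end{equation}
This is trivial if $|a-y|\ge\delta_0/3$, and follows from (G2) if $|a-y|\le\delta(y)/2$. In the remaining case $\delta(a),\delta(y)\le3|a-y|<\delta_0$. The set $F_a$ meets $\sigma_y$, and $v_a\le C|a-y|$ on $\sigma_y$. So $a$ and $y$ lie in a connected subset of $\overline G$ of diameter at most $C|a-y|$. As $G$ is a Jordan domain, every neighbourhood of this set contains a curve in $G$ from $a$ to $y$. Now (G2) gives \eqref{turning}.

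Next let $a<x<y$ be points of $\gamma$ at which $\delta\le\delta_0$. We claim that
\begin{equation}\label{expanding}
|\hat x-\hat a|\le|\hat y-\hat a|+C\big(\delta(x)+\delta(y)\big).
\end{equation}
It suffices to see that $\min_{\sigma_x}v_a\le\max_{\sigma_y}v_a$. If not, the crosscuts are disjoint, and we take $s$ strictly between these numbers. Then $F_a\cap\{v_a\le s\}$ lies on the side of $\sigma_x$ containing $a$, and $F_a\cap\{v_a\ge s\}$ lies on the side of $\sigma_y$ containing $0$. These sides are disjoint, while the two sets meet. This proves \eqref{expanding}.

Now fix a subarc $\gamma'$ and a small $\eps>0$. Choose $z_1$ minimizing $\delta$ on $\gamma'$. Having chosen $z_1,\dots,z_k$, let $z_{k+1}$ minimize $\delta$ among those $u\in\gamma'$ with $\delta(u)\le\eps|u-z_i|$ for all $i\le k$, if there are any. The process stops, since $\delta$ has a positive minimum on $\gamma'$. List the chosen points as $x_1<\dots<x_m$. Since $\delta(z_k)$ is nondecreasing in $k$,
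\begin{equation}\label{net}
\delta(x_i)\le\eps|x_i-x_j|\quad(i\ne j),\qquad
\delta(u)\ge\eps\min_i|u-x_i|\quad(u\in\gamma').
\end{equation}
Let $\beta$ be one of the arcs into which these points divide $\gamma'$. By \eqref{turning} and \eqref{net}, on $\beta$ the function $\delta$ is at least $c\eps$ times the distance to the set of endpoints of $\beta$. By (G3), the part of $\beta$ where this distance lies in $[s,2s]$ has length at most $C_\eps s$. Summing over dyadic $s$, we see that $\beta$ has length at most $C_\eps\diam\beta$. In view of \eqref{turning}, it remains to prove that
\begin{equation}\label{polygon}
\sum_{k=2}^m|x_k-x_{k-1}|\le C\diam\gamma'.
\end{equation}

If $m\ge2$, then $\delta(x_i)\le4\eps$ for all $i$. For small $\eps$, depending only on $r$, \eqref{expanding} and \eqref{net} give
\[
|\hat x_j-\hat x_i|\le|\hat x_k-\hat x_i|+\tfrac1{10}|\hat x_k-\hat x_j|\qquad(i<j<k).
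\]
By the law of cosines, the angle between $\hat x_k-\hat x_i$ and $\hat x_k-\hat x_j$ has cosine at least $-1/10$, so it is less than $100^\circ$. Since $100^\circ<120^\circ$, all the vectors $\hat x_k-\hat x_i$, $i<k$, lie in one sector of opening $100^\circ$. If a unit vector $e$ is within $10^\circ$ of its bisector, then by \eqref{turning}
\[
\re\big(\bar e(\hat x_k-\hat x_i)\big)\ge\tfrac12|\hat x_k-\hat x_i|\ge c|x_k-x_{k-1}|\qquad(i<k).
\]
Thus $J_k=\int_{|e|=1}\max_{i\le k}\re(\bar e\hat x_i)\,|de|$ satisfies $J_k-J_{k-1}\ge c|x_k-x_{k-1}|$. As $J_m-J_1\le C\diam\gamma'$, we obtain \eqref{polygon}.
\end{proof}

\section{Solid sets}\label{solid}

Let $K$ be a $\CC$-convex compact set. A hyperplane $H=\{\pi=0\}$ \emph{separates} $K$ if $K\setminus H$ is disconnected. By Lemma \ref{basic}(b), this happens exactly when $\pi(K)\setminus\{0\}$ is disconnected. We call $H$ \emph{stable} if it is not a limit of hyperplanes missing $K$. Stable hyperplanes meet $K$ and form an open set.

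\begin{defn}
A $\CC$-convex compact set in $\CC^d$, $d\ge2$, is \emph{solid} if no hyperplane contains it and no hyperplane separates it.
\end{defn}

The image of a solid set under an affine map onto $\CC^2$ is solid. Its image under a nonconstant affine function is a closed Jordan domain, by Proposition \ref{spiral} and Lemma \ref{jordan}. To treat the sections we need two lemmas.

\begin{lem}\label{stable}
Let $K\subset\CC^d$, $d\ge2$, be a $\CC$-convex compact set, and let $H=\{\pi=0\}$.
\begin{itemize}
\item[(a)] $H$ is stable if and only if $0\in\pi(K)^\circ$. In this case $\pi$ has no continuous logarithm on $K\setminus H$.
\item[(b)] If $H$ is stable, then the interior of $K\cap H$ relative to $H$ is $K^\circ\cap H$.
\end{itemize}
\end{lem}

\begin{proof}
(a) If $0\notin\pi(K)^\circ$, then $H$ is a limit of parallel hyperplanes missing $K$. Suppose instead that $\overline\Delta(0,\eps)\subset\pi(K)$. A logarithm of $\pi$ on $K\cap\{|\pi|=\eps\}$ would be constant on the fibres, and would descend to a logarithm on the circle. So there is none. By Lemma \ref{basic}(a), $\pi$ is then not a limit of functions without zeros on $K$.

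(b) Suppose that a relative interior point $a$ lies in $\partial K$. By (F2), some affine functions without zeros on $K$ converge to a nonconstant $\ell$ with $\ell(a)=0$. By Hurwitz's theorem $\ell$ vanishes on $H$, so $H$ is not stable.
\end{proof}

\begin{lem}\label{lifting}
Let $K$ be a $\CC$-convex compact subset of the unit ball of $\CC\times\CC^{d-1}$, with coordinates $(u,w)$, and let $E=K\cap\{w=0\}$. Assume that
\begin{equation}\label{slope}
|s|\le A(|\alpha|+|\beta|)\quad\text{whenever $\alpha u+\beta+s\cdot w$ has no zeros on $K$.}
\end{equation}
Let $\ell=u-q+s\cdot w$ have no zeros on $K$, where $|q|\le2$. Let $a,b\in E\setminus\Delta(q,t)$, where $0<t\le1$. Suppose that some $q'\notin E$ satisfies
\[
|q-q'|\le\eta\le t/10\qquad\text{and}\qquad|[a,b;q,q']|\ge1.
\]
Then every connected subset of $K$ containing $a$ and $b$ meets $\{|\ell|\le C\eta/t\}$, where $C$ depends only on $A$.
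\end{lem}

\begin{proof}
By (F2) there is a function $\ell'=u-q'+s'\cdot w$ without zeros on $K$. There is also a path of parameters $\tau\in\widehat\CC$ from $0$ to $1$ along which the hyperplanes $\{\ell+\tau(\ell'-\ell)=0\}$ miss $K$. The points $q+\tau(q'-q)$ form a path in $\widehat\CC\setminus E$ from $q$ to $q'$. It leaves $\Delta(q,t)$, for otherwise $|[a,b;q,q']|\le2\eta/(t-\eta)<1$. So $|\tau(q'-q)|=t$ for some $\tau$ on the path.

For this $\tau$, \eqref{slope} gives $|s+\tau(s'-s)|\le4A$. Hence $|s'-s|\le7A\eta/t$, and $|\ell'-\ell|\le C_0\eta/t$ on $K$. Where $|\ell|>4C_0\eta/t$ we have $|\ell'/\ell-1|<1/4$. So $\log(\ell/\ell')$ oscillates by less than $1$ on each connected subset of $K$ contained in this region. But its increment from $a$ to $b$ is $[a,b;q,q']$.
\end{proof}

\begin{thm}\label{structure}
If $K$ is solid, then $K^\circ\ne\emptyset$. For every line $L$ meeting $K^\circ$, the section $K\cap L$ is a closed Jordan domain with interior $K^\circ\cap L$. In particular $K^\circ$ is connected and dense in $K$.
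\end{thm}

\begin{proof}
Stable hyperplanes exist, by Lemma \ref{stable}(a).

\emph{Step 1. If $d=2$, the section by a stable line is a point or a closed Jordan domain.}
Choose coordinates as in Lemma \ref{lifting}, with the line $\{w=0\}$. Stability gives \eqref{slope}. If the assertion fails, take a Jordan curve as in Lemma \ref{jordan}, passing through $p$ and separating $a$ from $b$. Let $q_j,q_j'$ tend to $p$ along its two ends. Then $[a,b;q_j,q_j']\to\pm2\pi i$.

Choose functions $u-q_j+s_jw$ without zeros on $K$. A subsequence converges to some $\ell=u-p+sw$. By Lemma \ref{lifting}, every continuum in $K$ containing $a$ and $b$ meets $\{\ell=0\}$. But $\ell(a)$ and $\ell(b)$ are nonzero, so they are joined by a path avoiding $0$ in the closed Jordan domain $\ell(K)$. Its preimage in $K$ is a continuum, a contradiction.

\emph{Step 2. If $H$ is stable, no hyperplane of $H$ separates $K\cap H$.}
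Write the two subspaces as $\{\pi_2=0\}$ and $\{\pi_1=\pi_2=0\}$. The set $\pi_1(K\cap H)$ is the section of the solid set $(\pi_1,\pi_2)(K)$ by a stable line. By Step 1 no point disconnects it.

Hyperplanes meeting $K^\circ$ are stable. So Step 2 and Lemma \ref{stable}(b) reduce the assertion about $L$ to the case $d=2$, where it follows from Step 1 and Lemma \ref{stable}(b). The last assertion then follows by considering the lines through one interior point. It remains to prove that $K^\circ\ne\emptyset$.

\emph{Step 3. If $d=2$, then $K^\circ\ne\emptyset$.}
Otherwise every stable line meets $K$ in exactly one point, by Step 1 and Lemma \ref{stable}(b). Let $\{w=0\}$ be stable. All nearby lines are stable, so over a small disc in the $w$-plane $K$ is the graph of a Lipschitz function. Move a point of differentiability of this graph to the origin, and let $T$ be the real tangent plane there.

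For $b\in K\setminus\{0\}$, the continuum $K\cap\CC b$ accumulates at $0$. Hence $\CC b$ contains a nonzero vector of $T$. As $K$ is not contained in a line, $T$ is not complex. After a linear change of coordinates, $T=\RR^2$ and every point of $K$ is a complex multiple of a real vector.

The function $(z_1^2+z_2^2)/|z|^2$ is then unimodular on $K\setminus\{0\}$ and tends to $1$ at the origin. By Lemma \ref{basic}(a) it has a continuous square root $\lambda$ on $K$ with $\lambda(0)=1$. The function $\bar\lambda z_2$ is real and continuous on $K$. It vanishes only where $z_2=0$, and takes both signs near the origin. So $\{z_2=0\}$ separates $K$, a contradiction.

\emph{Step 4. If $d=2$, a stable line contains more than one point of $K$.}
Suppose that $\{w=0\}$ is stable and meets $K$ only at $p$. For $a\in K^\circ$ let $L_a$ be the line through $a$ and $p$. The proof of Lemma \ref{basic}(a) gives a continuous logarithm of $w$ on $K\setminus L_a$. Take $a,a'\in K^\circ$ with $L_a\ne L_{a'}$. The set $K\setminus(L_a\cup L_{a'})$ is connected, because $K^\circ$ is connected and dense. So the two logarithms can be glued to a logarithm on $K\setminus\{p\}$. This contradicts Lemma \ref{stable}(a).

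\emph{Step 5.} Let $d\ge3$ and let $H$ be stable. By Step 4, applied to the images used in Step 2, no hyperplane of $H$ contains $K\cap H$. By Step 2, $K\cap H$ is solid in $H$. By induction it has relative interior points, and these belong to $K^\circ$ by Lemma \ref{stable}(b).
\end{proof}

\section{Mergelyan type theorems}\label{mergelyan}

Up to and including Theorem \ref{solidthm}, $K$ is solid and $\Omega=K^\circ$. We normalize so that
\[
\overline B(0,2r)\subset\Omega\subset K\subset B(0,1).
\]
Constants depend only on $K$ unless otherwise indicated, and $\|\cdot\|$ is the supremum norm on $\Omega$. Since $\Omega$ is dense, $P(K)$ and $A(K)$ are closed subspaces of $H^\infty(\Omega)$.

For distinct points $z\in\Omega$ and $a\in B(0,r)$, let $\gamma_{z,a}$ be the geodesic joining them in the section of $\Omega$ through both. Put $\gamma_z=\gamma_{z,0}$. By Propositions \ref{spiral} and \ref{chordarc} and Theorem \ref{structure}, these curves are chord-arc with a common constant. We use them to construct a substitute for dilations.

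\begin{prop}\label{smoothing}
There are linear operators $T_\eps$ on $H^\infty(\Omega)$, $0<\eps\le1$, with the following properties.
\begin{itemize}
\item[(a)] $\|T_\eps\|\le C$, and $\|T_\eps f-f\|\to0$ as $\eps\to0$ for every $f\in A(K)$.
\item[(b)] $T_\eps$ multiplies the homogeneous term of degree $j$ in the Taylor series at $0$ by a number $\lambda_j(\eps)$, which tends to $1$ as $\eps\to0$. In particular $T_\eps P(K)\subset P(K)$.
\item[(c)] $\|\partial^\alpha T_\eps f\|\le C_{\eps,\alpha}\|f\|$ for every multi-index $\alpha$.
\item[(d)] If $|f(p)|\le|p-z|^{-N}$ for all $z\in\Omega\setminus\{0\}$ and $p\in\gamma_z\setminus\{z\}$, then $\|T_\eps f\|\le C_{\eps,N}$.
\end{itemize}
\end{prop}

\begin{proof}
Write the points of $\gamma_{z,a}\setminus\{z\}$ as $z+e^{-s}(a-z)$, with $s=0$ at $a$. Parametrize by $x\ge0$, where $e^{-x}$ is the fraction of the length lying between the point and $z$. The chord-arc estimate gives
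\begin{equation}\label{path}
s(0)=0,\qquad|s'(x)|\le C,\qquad|\re s(x)-x|\le C.
\end{equation}
So all these paths lie in one region $S_A=\{s:|s|\le A(A+\re s)\}$. Call an entire function $k$ \emph{admissible} if $k(s)=O(e^{-N|s|})$ on $S_A$ for all $A$ and $N$. For such $k$ put
\[
I_kf(z,a)=\int f\big(z+e^{-s}(a-z)\big)k(s)\,ds,
\]
along the path $s(x)$, or along the positive real axis if $z=a$. Then $|I_kf|\le C_k\|f\|$.

The set of $s$ for which $z+e^{-s}(a-z)\in\Omega$ is simply connected, being the universal cover of a punctured simply connected domain. It contains a right half-plane. So we may integrate along any path in this set which starts at $0$ and eventually follows the positive real axis. One such path serves for all nearby $(z,a)$. Hence $I_kf$ is holomorphic on $\Omega\times B(0,r)$, and differentiation under the integral gives
\[
\partial_z^\alpha I_kf=\partial_a^\alpha I_{k_\alpha}f,\qquad k_\alpha(s)=(e^s-1)^{|\alpha|}k(s).
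\]
The function $k_\alpha$ is admissible. By Cauchy's estimates in $a$,
\begin{equation}\label{derivatives}
|\partial_z^\alpha I_kf(z,0)|\le C_{k,\alpha}\|f\|.
\end{equation}

Let $h(s)=-\frac{d}{ds}\big(1/\Gamma(1+s)\big)$. It is admissible by Stirling's formula, and $\int_0^\infty h=1$. Define $T_\eps f(z)=I_kf(z,0)$ with $k(s)=\eps h(\eps s)$. By \eqref{path}, $|k(s(x))s'(x)|\le C\eps e^{-\eps x}$. This gives $\|T_\eps\|\le C$. If $\omega$ is the modulus of continuity of $f\in A(K)$, it also gives
\[
\|T_\eps f-f\|\le C\int_0^\infty\eps e^{-\eps x}\omega(Ce^{-x})\,dx\longrightarrow0.
\]
For $z$ near $0$ we may integrate along the real axis. This gives (b), with $\lambda_j(\eps)=\int_0^\infty(1-e^{-s/\eps})^jh(s)\,ds$. Part (c) is \eqref{derivatives}. In (d), if $|z|\ge r$, the point $p$ with parameter $x$ satisfies $|p-z|\ge ce^{-x}$, and admissibility gives the bound. For $|z|<r$ use the maximum principle.
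\end{proof}

A function with bounded derivatives on $\Omega$ need not extend smoothly to a neighbourhood of $K$, since $K$ may have narrow slits. We locate the slits by means of the dual complement. Put
\[
\ell_\xi(z)=1-\xi\cdot z,\qquad K^*=\{\xi\in\CC^d:\ell_\xi\text{ has no zeros on }K\}.
\]
Then $B(0,1)\subset K^*\subset B(0,1/(2r))$, and every hyperplane missing $K$ is the zero set of some $\ell_\xi$ with $\xi\in K^*$. For $\xi\ne0$ the map
\begin{equation}\label{dualslice}
\lambda\xi\longmapsto1-1/\lambda
\end{equation}
takes $K^*\cap\CC\xi$ conformally onto $\widehat\CC\setminus\ell_\xi(K)$. So this section is a Jordan domain. For $\xi\in K^*$ let $\gamma^*_\xi$ be its geodesic from $0$ to $\xi$, with $\gamma_0^*=\{0\}$. Define
\[
\cF_t=\{0\}\cup\bigcup_{\xi\in K^*}\{\zeta\in\gamma_\xi^*:|\zeta-\xi|\ge t\},
\qquad m_t(p)=\inf_{\zeta\in\cF_t}|\ell_\zeta(p)|.
\]
The function $m_t$ is at most $1$, is nondecreasing in $t$, and is Lipschitz in $p$ with constant $1/(2r)$. Moreover $-\log m_t$ is plurisubharmonic where $m_t>0$. In the next three lemmas $t>0$ is smaller than a constant depending only on $K$.

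\begin{lem}\label{separation}
We have $m_t>0$ on $K$, and
\[
m_t(p)\ge c\min(t,|p-z|)^2\qquad(z\in\Omega\setminus\{0\},\ p\in\gamma_z).
\]
\end{lem}

\begin{proof}
Let $\zeta\in\cF_t$ and $E=\ell_\zeta(K)$. Suppose that $\dist(0,E)\le\eta$, where $\eta/t$ is small. We claim that
\begin{equation}\label{slit}
E\cap\overline\Delta(0,C\eta)\text{ meets two components of }E\cap\Delta(0,2rt).
\end{equation}
Let $\zeta\in\gamma_\xi^*$ with $|\zeta-\xi|\ge t$. The map \eqref{dualslice}, formed with $\zeta$, sends $0,\zeta,\xi$ to $\infty,0,q_0$, where $|q_0|=|\xi-\zeta|/|\xi|>2rt$. By (G1), applied in $K^*\cap\CC\zeta$, some crosscut of $\widehat\CC\setminus E$ lies in $\Delta(0,C\eta)$ and separates $q_0$ from $\infty$. By (G4) its endpoints cannot be joined in $E\cap\Delta(0,2rt)$. This proves \eqref{slit}.

Suppose that $m_t$ has a zero on $K$. Then there are $\zeta_j\in\cF_t$ converging to some $\zeta\notin K^*$. By \eqref{slit} there are $x_j,y_j\in K$ with $\ell_\zeta(x_j),\ell_\zeta(y_j)\to0$ which lie in different components of $K\cap\{|\ell_{\zeta_j}|<2rt\}$. But $\ell_\zeta(K)$ is a closed Jordan domain. So by Lemma \ref{basic}(b), for large $j$ they lie in one component of $K\cap\{|\ell_\zeta|<rt\}$. This is a contradiction.

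For the estimate, we may decrease $t$ and assume $|p-z|\ge t$. Suppose that $\zeta\in\cF_t$, that $\eta=|\ell_\zeta(p)|$, and that $\eta/t^2$ is small. Then $|p|\ge r$. Choose unitary coordinates $(u,w)$ in which $\CC z=\{w=0\}$. Then \eqref{slope} holds with $A=1/(2r)$. The zero $q$ of $\ell_\zeta$ on this line lies outside $K$, and $|q-p|\le2\eta$.

By (G1), the section of $\Omega$ by this line has a crosscut in $\Delta(p,C\eta)$ separating $0$ from $z$. Close it up by an arc in the exterior of the section. By (G4), two points $q_+,q_-$ near the ends of this arc satisfy
\[
|q_\pm-q|\le C\eta,\qquad|[0,z;q_+,q_-]|\ge2\pi-C\eta/t\ge2.
\]
Hence $|[0,z;q,q']|\ge1$ for $q'=q_+$ or for $q'=q_-$.

Apply Lemma \ref{lifting} to $\ell=-q\ell_\zeta$, with $t/2$ in place of $t$, and then Lemma \ref{basic}(b). We find that $\ell_\zeta(0)=1$ and $\ell_\zeta(z)$ lie in different components of $E\setminus\overline\Delta(0,C\eta/t)$. Also $|\ell_\zeta(z)|\ge t/4$. Since $\eta/t^2$ is small, Lemma \ref{neck} applies with the radii $C\eta/t$ and $rt/2$. Its conclusion contradicts \eqref{slit}. So $\eta\ge ct^2$.
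\end{proof}

\begin{lem}\label{cover}
If $|p|<2$ and $m_t(p)>0$, then $\dist(p,K)\le28t$.
\end{lem}

\begin{proof}
For a unit vector $e$, the complement in $\widehat\CC$ of $\{\lambda:\lambda e\in K^*\}$ is $1/(e\cdot K)$. It depends continuously on $e$ in the Hausdorff metric. By Carath\'eodory's kernel theorem, the Riemann maps $\phi_e$ onto these domains, with $\phi_e(0)=0$ and $\phi_e'(0)>0$, depend continuously on $e$. Hence
\[
\gamma_\xi^*(\tau)=\phi_e\big(\tau\phi_e^{-1}(|\xi|)\big)e,\qquad e=\xi/|\xi|,
\]
is continuous on $K^*\times[0,1]$; at $\xi=0$ use the Schwarz lemma. In particular $K^*$ is contractible.

The function $\diam\gamma_\xi^*([\tau,1])+t(1-\tau)$ is continuous in $(\xi,\tau)$ and strictly decreasing in $\tau$. Let $\tau(\xi)$ be the point where it equals $3t$, or $0$ if there is none. Put $\xi^\flat=\gamma_\xi^*(\tau(\xi))$. Then $\xi^\flat$ depends continuously on $\xi$, and $|\xi^\flat-\xi|\le3t$. Also $\xi^\flat\in\cF_t$, since either $\xi^\flat=0$ or the arc from $\xi^\flat$ to $\xi$ has diameter at least $2t$.

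Thus $\xi\mapsto\ell_{\xi^\flat}(p)$ has no zeros, and so has a continuous logarithm on $K^*$. It differs from $\ell_\xi(p)$ by at most $6t$. Therefore $\ell_\xi(p)$ has a continuous logarithm on $X=\{\xi\in K^*:|\ell_\xi(p)|=7t\}$.

Suppose that $\dist(p,K)>28t$. For $|v|=7t\le1/2$ the point $p/(1-v)$ is outside $K$, and the equation $\ell_\xi(p)=v$ says that $\ell_\xi$ vanishes there. By (F2), $\xi\mapsto\ell_\xi(p)$ is an open map of $X$ onto the circle $\{|v|=7t\}$ with connected fibres. The logarithm descends to this circle, which is impossible.
\end{proof}

\begin{lem}\label{join}
There is a constant $C_1$ with the following property. If $x,y\in\Omega$, $|x-y|\le t$ and $m_t(x)\ge C_1|x-y|$, then $x$ and $y$ are joined in $\Omega$ by a curve of diameter at most $Ct$ and length at most $C$.
\end{lem}

\begin{proof}
If $|x|<r$ or $x=y$, take the segment. Otherwise put $A=2/r$ and choose $x'\in\gamma_x$ with $|x'-x|=A|x-y|$. The arc of $\gamma_x$ from $x$ to $x'$ has length at most $Ct$. There is $\kappa\in\CC$ with $x'+\kappa(x-x')=0$. So the line $L$ through $x'$ and $y$ contains $a=\kappa(y-x)$, and $|a|\le1/A<r$.

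Let $G=\Omega\cap L$, and let $I$ be the segment from $y$ to $x'$. If $C_1$ is large, no $\ell_\zeta$ with $\zeta\in\cF_t$ vanishes on $I$. Let $\beta$ be the loop formed by a curve in $G$ from $x'$ to $y$, followed by $I$.

Let $q\in L\setminus K$ satisfy $\dist(q,I)\ge8t$, and choose $\xi\in K^*$ with $\ell_\xi(q)=0$. Since $|\ell_\xi(a)|\ge1/2$,
\[
|\ell_\xi(u)|\ge\frac{|u-q|}{2(2+|u-q|)}>t\qquad(u\in I).
\]
Every $\zeta\in\gamma_\xi^*$ belongs to $\cF_t$ or is within $t$ of $\xi$. In both cases $\ell_\zeta$ has no zeros on $\beta$. As $\ell_0=1$, the winding number of $\beta$ about $q$ is zero.

Let $\Delta\subset L$ be the disc with centre $y$ and radius $(A+10)t$. Every point of $L\setminus(G\cup\Delta)$ is a limit of such points $q$, so $\beta$ is null-homologous in $G\cup\Delta$. By the Mayer--Vietoris sequence, $x'$ and $y$ lie in one component of $G\cap\Delta$. By (G2) the geodesic of $G$ joining them has diameter at most $Ct$. Comparing it with $\gamma_{x',a}\cup\gamma_{y,a}$, we see that its length is at most $C$.
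\end{proof}

We can now prove the approximation theorem for solid sets.

\begin{thm}\label{solidthm}
Let $K$ be solid. There are uniformly bounded linear operators of finite rank $S_j:H^\infty(\Omega)\to P(K)$ such that $S_jf\to f$ pointwise on $\Omega$ for every $f\in H^\infty(\Omega)$, and uniformly on $K$ for every $f\in A(K)$. In particular $P(K)=A(K)$.
\end{thm}

\begin{proof}
Fix $\eps$. We show that $T_\eps^2$ is a norm limit of finite rank operators with values in $P(K)$. In doing so we allow constants to depend on $\eps$. Let $\|f\|\le1$ and $g=T_\eps f$, so that each derivative of $g$ is bounded.

Let $\rho>0$ be small, and put
\[
t=\rho^{1/4},\qquad M=4d+4,\qquad W=\{p:|p|<2,\ m_\rho(p)>0\}.
\]
The open set $W$ is pseudoconvex, since $\max\big(-\log m_\rho,-\log(4-|p|^2)\big)$ is a plurisubharmonic exhaustion. It contains $K$ by Lemma \ref{separation}, and lies within distance $28\rho$ of $K$ by Lemma \ref{cover}. On $W$ we have $0<m_\rho\le m_t\le1$.

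For $x\in\Omega$ let $Q_x$ be the Taylor polynomial of $g$ at $x$ of degree $N=4M$. If $p\in W$ and $x,y\in\Omega\cap B(p,30\rho)$, then
\begin{equation}\label{taylor}
|Q_x(p)-Q_y(p)|\le C\rho^Mm_t(p)^{-M}.
\end{equation}
This is trivial if $m_t(p)\le C_2\rho$. Otherwise, if $C_2$ is large enough, Lemma \ref{join} applies. Along the curve it provides, the differential of $v\mapsto Q_v(p)$ is $D^{N+1}g(v)\big((p-v)^N,dv\big)/N!$. Integration gives the bound $Ct^N=C\rho^M$, which proves \eqref{taylor}.

Take a finite smooth partition of unity $\{\chi_i\}$ on $W$ with bounded overlap, supports of diameter at most $\rho$, and $|\nabla\chi_i|\le C/\rho$. Choose $x_i\in\Omega$ so that the support of $\chi_i$ lies in $B(x_i,30\rho)$. Put $\tilde g=\sum\chi_iQ_{x_i}$. Since $\sum\bar\partial\chi_i=0$ and $g(p)=Q_p(p)$, \eqref{taylor} gives
\[
|\bar\partial\tilde g|\le C\rho^{M-1}m_t^{-M}\quad\text{on }W,\qquad
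|g-\tilde g|\le C\rho^Mm_t^{-M}\quad\text{on }\Omega.
\]
Apply H\"ormander's theorem \cite[Theorem 4.4.2]{Hor} on $W$ with the plurisubharmonic weight $-2M\log m_t$. The solution of $\bar\partial u=\bar\partial\tilde g$ of least weighted norm satisfies
\[
\int_W|u|^2m_t^{2M}\le C\int_W|\bar\partial\tilde g|^2m_t^{2M}\le C\rho^{2M-2}.
\]
The function $g_\rho=\tilde g-u$ is holomorphic on $W$. It belongs to $P(K)$ by (F3) and the Oka--Weil theorem. It depends linearly on finitely many Taylor coefficients of $g$.

For $p\in\Omega$ let $B$ be the ball with centre $p$ and radius $R=r\,m_\rho(p)$. Then $B\subset W$ and $m_t\ge m_t(p)/2$ on $B$. The standard interior estimate
\[
|u(p)|\le C\Big(R^{-d}\|u\|_{L^2(B)}+R\sup_B|\bar\partial u|\Big)
\]
now gives
\[
|g(p)-g_\rho(p)|\le C\rho^{M-1}m_t(p)^{-M}m_\rho(p)^{-d}.
\]
If $p\in\gamma_z$, then $m_t(p)\ge c\rho^{1/2}|p-z|^2$ and $m_\rho(p)\ge c\rho^2|p-z|^2$ by Lemma \ref{separation}. Since $M/2-1-2d=1$,
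\[
|g(p)-g_\rho(p)|\le C\rho\,|p-z|^{-2M-2d}.
\]
By Proposition \ref{smoothing}(d), $\|T_\eps^2f-T_\eps g_\rho\|\le C\rho$. The operator $f\mapsto T_\eps g_\rho$ has finite rank and takes values in $P(K)$, as required.

Choose such an operator $S_j$ within $1/j$ of $T_{1/j}^2$. By Proposition \ref{smoothing}(a) the $S_j$ are uniformly bounded and converge to the identity on $A(K)$. For $f\in H^\infty(\Omega)$, the Taylor coefficients of $S_jf$ at $0$ converge to those of $f$, by Proposition \ref{smoothing}(b). As $\Omega$ is connected, Montel's theorem completes the proof.
\end{proof}

We come to the main result. As in \cite{FGMN}, the tensor product of two function algebras is the uniform closure of the finite sums of products of their elements.

\begin{thm}\label{main}
Let $K\subset\CC^d$ be a $\CC$-convex compact set. Then
\[
P(K)=A_D(K).
\]
More generally, for every compact set $K'\subset\CC^m$,
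\[
A_D(K\times K')=P(K)\otimes A_D(K').
\]
\end{thm}

\begin{proof}
The first assertion is the case where $K'$ is a point. The algebra $\mathcal B=P(K)\otimes A_D(K')$ is contained in $A_D(K\times K')$. Let $f\in A_D(K\times K')$, and let $\mu\ne0$ be an extreme point of the unit ball of the measures annihilating $\mathcal B$. By the Hahn--Banach and Krein--Milman theorems, it suffices to prove that $\int f\,d\mu=0$.

The intersection of a chain of $\CC$-convex compact sets is $\CC$-convex. So there is a minimal $\CC$-convex compact set $K_0\subset K$ such that $K_0\times K'$ supports $\mu$. We claim that no hyperplane separates $K_0$.

Suppose that $\{\pi=0\}$ does. Then the full continuum $E=\pi(K_0)$ is the union of two proper compact subsets $E_1,E_2$ with $E_1\cap E_2=\{0\}$, and $0\in\partial E$. Every boundary point of $E$ is a peak point for $P(E)$ \cite[Chapter II]{Gam}. Let $h\in P(E)$ peak at $0$, and let $\chi$ be the characteristic function of $E_1\setminus\{0\}$. The functions $\chi(1-h^j)$ belong to $A(E)$, hence to $P(E)$ by Mergelyan's Theorem. They converge boundedly to $\chi$. So $(\chi\circ\pi)\mu$ annihilates $\mathcal B$.

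Since $\mu$ is extreme, $\chi\circ\pi$ is constant $\mu$-almost everywhere. Therefore $\mu$ is supported by $\big(K_0\cap\pi^{-1}(E_i)\big)\times K'$ for $i=1$ or $i=2$. The set $K_0\cap\pi^{-1}(E_i)$ is $\CC$-convex. Indeed, on lines where $\pi$ is constant there is nothing to check. On any other line its section is identified with $F\cap E_i$, where $F\subset E$ is empty or a full continuum. If nonempty, $F\cap E_i$ is a retract of $F$, hence a full continuum. This contradicts minimality and proves the claim.

Thus $K_0$ is contained in a line or is solid in its affine span. In both cases we show that $f|_{K_0\times K'}\in P(K_0)\otimes A_D(K')$, which gives $\int f\,d\mu=0$.

In the first case, $z\mapsto f(z,\cdot)$ is a continuous $A_D(K')$-valued function on the planar set $K_0$, holomorphic on its interior \cite[Lemma 4.4]{FGMN}. It is a uniform limit of polynomials with coefficients in $A_D(K')$, by the Banach-valued form of Mergelyan's Theorem \cite[Corollary 6.2]{GG} and Runge's Theorem.

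In the second case we work in the affine span of $K_0$. The functions $f(\cdot,w)$, $w\in K'$, form a compact subset of $A(K_0)$. So the operators of Theorem \ref{solidthm} satisfy $S_j\big(f(\cdot,w)\big)(z)\to f(z,w)$ uniformly on $K_0\times K'$. Each approximating function is a finite sum
\[
\sum_ip_i(z)\int_{K_0}f(\zeta,w)\,d\nu_i(\zeta),
\]
where $p_i\in P(K_0)$ and the $\nu_i$ are measures. The integrals are uniform limits of linear combinations of the functions $f(\zeta,\cdot)$, so they belong to $A_D(K')$. This completes the proof.
\end{proof}

\section{Applications}\label{applications}

We first apply Theorem \ref{main} to polynomial hulls, and to sets without analytic structure.

\begin{cor}
Let $K\subset\CC^d$ be a compact set whose polynomial hull $\widehat K$ is $\CC$-convex. A function on $K$ is a uniform limit of polynomials if and only if it extends to an element of $A_D(\widehat K)$.
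\end{cor}

\begin{proof}
Restriction is an isometry of $P(\widehat K)$ onto $P(K)$.
\end{proof}

\begin{cor}
A $\CC$-convex compact set $K$ satisfies $P(K)=C(K)$ if and only if it contains no nonconstant analytic disc.
\end{cor}

\begin{proof}
The absence of such discs is equivalent to $A_D(K)=C(K)$.
\end{proof}

Let $\overline{\mathcal O}(K)$ denote the uniform closure of the functions holomorphic near $K$.

\begin{cor}
Let $K_1,\dots,K_n$ be $\CC$-convex compact sets of arbitrary dimensions, and let $K=K_1\times\dots\times K_n$. Then $P(K)=A_D(K)$. If a compact set $K'$ satisfies $\overline{\mathcal O}(K')=A_D(K')$, then
\[
\overline{\mathcal O}(K\times K')=A_D(K\times K').
\]
\end{cor}

\begin{proof}
Applying Theorem \ref{main} $n$ times gives $A_D(K\times K')=P(K)\otimes A_D(K')$ for every compact set $K'$. Both assertions follow.
\end{proof}

For closures of domains the theorem takes its classical form. We also obtain an analogue of Farrell's theorem on bounded approximation.

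\begin{cor}
Let $K\subset\CC^d$, $d\ge2$, be a $\CC$-convex compact set which is the closure of a domain. Then $P(K)=A(K)$, and this algebra has the bounded approximation property. There is a constant $C$ such that every $f\in H^\infty(K^\circ)$ is the pointwise limit on $K^\circ$ of polynomials bounded on $K$ by $C\|f\|$.
\end{cor}

\begin{proof}
The complement of a hyperplane in a domain is connected and dense. So $K$ is solid, and Theorem \ref{solidthm} applies.
\end{proof}

\section{Appendix: Two examples}\label{appendix}

The first example shows how the two cases of the dichotomy can be mixed.

\begin{ex}
Let $\varphi,\psi$ be real $C^2$ functions on $[-1,1]$ with $|\varphi''|,|\psi'|,|\psi''|\le1/10$. Put $\Phi(x,s)=x+i\big(\varphi(x)+\psi(x)s\big)$ and
\[
K=\big\{(\Phi(x,s),w)\in\CC^2:x,s\in\RR,\ x^2+s^2+|w|^2\le1\big\}.
\]
We check that $K$ is $\CC$-convex. Its nonempty sections by lines $\{u=\text{const}\}$ are discs or points. Its section by $\{w=\alpha u+\beta\}$ is identified with $\Phi(Q)$, where $Q$ is the set on which $x^2+s^2+|\alpha\Phi+\beta|^2\le1$.

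Take two points of $Q$ with difference $e=(e_1,e_2)$, and regard $w=\alpha\Phi+\beta$ as a function on the segment joining them, parametrized by $[0,1]$. Then
\[
|e|\le2,\qquad|\alpha e_1|\le2,\qquad|w'|\ge|\alpha e_1|,\qquad|w''|\le\tfrac12|\alpha e_1||e|.
\]
Hence $|w|\le2$ on the segment. The second derivative of $x^2+s^2+|w|^2$ is therefore at least $2|e|^2+2|\alpha e_1|^2-2|\alpha e_1||e|\ge0$. So $Q$ is convex. If $Q$ is nonempty, $\Phi(Q)$ is a continuum meeting each vertical line in an interval, and so it is full.

If $\psi=0$, then $K$ is a Levi-flat hypersurface and $A_D(K)\ne A(K)$. If $\psi$ is positive on $(-1,1)$ and vanishes to infinite order at the endpoints, then $K$ is solid and has cusps of infinite order. If $\psi$ vanishes exactly on a Cantor set of positive length, then $K^\circ$ has infinitely many components and uncountably many lines separate $K$.
\end{ex}

In one variable, $K$ itself need not be connected. In several variables the connectedness of the sections cannot be dropped.

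\begin{ex}
Stolzenberg \cite{Sto} constructed a compact set $X\subset\CC^2$ whose hull $K=\widehat X$ is different from $X$ and contains no analytic disc. Since $K$ is polynomially convex, $L\setminus K$ is connected for every line $L$. But $A_D(K)=C(K)$, while every function in $P(K)$ attains its maximum modulus on $X$. Thus $P(K)\ne A_D(K)$.
\end{ex}

\end{document}
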